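\documentclass{llncs}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsmath}
\usepackage{cite}

\newcommand{\Oh}{\mathcal{O}}
\newcommand{\Ot}{\tilde{\mathcal{O}}}
\newcommand{\pt}{\mathrm{point}}
\newcommand{\nx}{\mathrm{next}}
\newcommand{\Fam}{\mathcal{F}}

\title{Function Inversion without Randomness}
\author{Claude}
\date{Autonomous unpublished manuscript}
\institute{}

\begin{document}
\maketitle

\begin{abstract}
In the \emph{function inversion problem} we can evaluate a function $f$ on $N$ points, and we want a small data structure that finds a preimage of any given value. Fiat and Naor showed in 1991 that $\Ot(N/t)$ space and $\Ot(t^3)$ query time suffice for every $f$, but their construction and its successors rely on random hash functions. We attain this trade-off deterministically, with $\Ot(N)$ preprocessing time and only $\Ot(N/t)$ working space. The data structure needs only comparisons of function values, and it also answers rank and selection queries. With $\Ot(N^{3/2})$ preprocessing time we also derandomize the collision-sensitive trade-off of Fiat and Naor and the small-space trade-off of Golovnev, Guo, Peters and Stephens-Davidowitz.
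\end{abstract}

\section{Introduction}

Let $f$ be a function on $[N]=\{0,\ldots,N-1\}$ that we can evaluate at any point. An \emph{inversion query} specifies a value $y$ and asks for a point $x$ with $f(x)=y$, if there is one. The \emph{function inversion problem} is to answer such queries quickly with a data structure much smaller than the table of $f$.

The problem comes from cryptanalysis~\cite{Hellman,Oechslin} and has become a general tool for saving space in data structures. Its applications include 3SUM-indexing and preprocessed 3SUM~\cite{KP,GGHPV,DG,KKMV}, string indexing~\cite{CK,Gapped,BBM}, searching in implicit sets~\cite{ACDI}, and nearest neighbor search~\cite{McCauley}.

We state all trade-offs for space $\Ot(N/t)$, where $\Ot$ hides factors polylogarithmic in $N$. Hellman~\cite{Hellman} gave a heuristic solution for random functions with query time $\Ot(t^2)$. Fiat and Naor~\cite{FN} proved the bound $\Ot(t^2Nq)$, where $q$ is the probability that two random points have the same value, and the bound $\Ot(t^3)$ for every function. Golovnev et al.~\cite{GGPS} improved the latter to $\Ot(t\sqrt N)$ for $t\ge N^{1/4}$. Recently, Naor and Sieradzki~\cite{NS} and Dinur et al.~\cite{DGYZ} gave rigorous versions of Oechslin's rainbow tables~\cite{Oechslin}. The first of these papers also improves the Fiat--Naor bounds by a factor $\log N$, and the second treats the reporting of all preimages. Kuszmaul and Kuszmaul~\cite{KK} obtained optimal bounds for very small query times. The best general lower bound on the query time is $\tilde\Omega(t)$~\cite{Yao,CK}.

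The three general trade-offs are all obtained by drawing hash functions at random. One can check the outcome and start over if it is bad~\cite{DG}, but this still requires random bits. The scheme of~\cite{GGPS} depends on randomness even more strongly, since its query algorithm reads a shared random string longer than the data structure. As noted in~\cite{DG}, the method of~\cite{GGPS} for removing this string makes the query algorithm non-uniform and the preprocessing computationally unbounded. We are not aware of an earlier efficient deterministic construction for any of the three trade-offs.

\begin{table}[t]
\centering
\small
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{|c|c|c|c|c|l|}
\hline
\textbf{Query} & \textbf{Randomness} & \multicolumn{2}{c|}{\textbf{Preprocessing}} & \textbf{Range} & \textbf{Reference}\\
\cline{3-4}
 & & Time & Space & & \\
\hline
$t^3$ & in preprocessing & $N$ & & $t\le N^{1/3}$ & \cite{FN,NS}\\
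$t^3$ & none & $N$ & $N/t$ & $t\le N^{1/3}$ & Theorem~\ref{thm:main}\\
\hline
$t\sqrt N$ & shared string & $N$ & & $N^{1/4}\le t\le\sqrt N$ & \cite{GGPS}\\
$t\sqrt N$ & none & $t^2\sqrt N$ & $t\sqrt N$ & $N^{1/4}\le t\le\sqrt N$ & Theorem~\ref{thm:small}\\
\hline
$t^2Nq$ & in preprocessing & $N$ & & $t\le\sqrt N$ & \cite{FN,NS}\\
$t^2Nq$ & none & $N+t/q$ & $N$ & $t\le\sqrt N$ & Theorem~\ref{thm:collision}\\
\hline
\end{tabular}
\smallskip
\caption{Function inversion in space $N/t$, with polylogarithmic factors omitted. Here $q\ge 1/N$ is the collision probability of $f$. Working space is listed for the new constructions only.\label{tab:results}}
\end{table}

\paragraph{Our Results}
We show that none of the three trade-offs needs randomness. The following solutions use $\Ot(N/t)$ space. All algorithms are uniform and deterministic, and all bounds hold in the worst case.
\begin{itemize}
\item A solution with query time $\Ot(t^3)$, built in $\Ot(N)$ time and $\Ot(N/t)$ working space. It works for any total order given by comparisons and supports searching, ranking and selection.
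\item For $N^{1/4}\le t\le\sqrt N$, a solution with query time $\Ot(t\sqrt N)$, built in $\Ot(t^2\sqrt N)$ time.
\item A solution with query time $\Ot(t^2Nq)$, built in $\Ot(N+t/q)$ time. This gives Hellman's trade-off for every function with $q=\Oh(1/N)$.
\end{itemize}

\noindent The first solution is our main result. Its preprocessing is optimal up to polylogarithmic factors in both time and space: it must read almost all of $f$ if queries take $o(N)$ time, and it must hold the data structure. It yields a deterministic index for 3SUM and a deterministic suffix array in sublinear space (Corollaries~\ref{cor:sum} and~\ref{cor:text}). Table~\ref{tab:results} compares the bounds. The other two solutions take up to $\Ot(N^{3/2})$ time to build, and we do not know how to make this near-linear in general. We have not optimized logarithmic factors and do not match those of~\cite{NS,KK}.

Our main technique is a new layout of the hash chains. Each step of the chains is confined to a small slice of the domain, so that we can afford to inspect the whole slice when choosing the hash function for that step. This causes many collisions, which we resolve with a short tag chosen afterwards.

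Several ingredients are known. A separate hash function for each step is the idea of rainbow tables~\cite{Oechslin}, which are analyzed under pairwise independence in~\cite{NS}. The tag is a hidden state in the sense of Barkan, Biham and Shamir~\cite{BBS}. We assemble each hash function from fingerprints over a small field, selected one at a time by counting collisions. Bille et al.~\cite{BGKLV} used this method to derandomize Karp--Rabin fingerprints~\cite{KR}, and a related greedy choice underlies deterministic dictionaries~\cite{HMP}. We combine it with a small-bias family~\cite{AGHP} and a pessimistic estimator~\cite{Raghavan}. Randomized inversion was applied to ranking and selection in~\cite{ACDI}, and to listing preimages in~\cite{McCauley,DGYZ}.

\paragraph{Preliminaries}
We use a word RAM with words of $\Theta(\log N)$ bits and measure space in words. Function values are nonnegative integers of $\Oh(\log N)$ bits. The input is an oracle that takes unit time and occupies no space. Dictionaries are balanced search trees, and logarithms are binary. By padding the domain with points that have new, distinct and larger values, and by rounding $t$, we may assume that $N\ge256$ is a power of $16$ and that $t$ is a power of two.

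For a possibly partial function $g$ on $[N]$ and a set $Q\subseteq[N]$, let
\[
C_g(Q)=\sum_b |Q\cap g^{-1}(b)|^2 .
\]
This is the number of ordered pairs $(x,x')\in Q^2$, including those with $x=x'$, on which $g$ is defined and equal. In particular $q=C_f([N])/N^2$. A \emph{key} is a bit string of a fixed length $w=\Theta(\log N)$. A \emph{hash function} is a function on keys that can be stored in $\Ot(1)$ space and evaluated in $\Ot(1)$ time.

\section{Listing Preimages}\label{sec:listing}

This section presents the data structure behind all three solutions. It handles functions for which a typical point shares its value with $\Oh(B)$ points.

\begin{theorem}\label{thm:listing}
Let $B\le t\le\sqrt N$ be powers of two. Let $g$ be a function on $[N]$ that can be evaluated in $\Ot(1)$ time, takes $d$ distinct values, and satisfies $C_g([N])=\Oh(BN)$. There is a data structure of size $\Ot(N/t)$ that, given a value $b$, finds an element of $g^{-1}(b)$ or reports that there is none in $\Ot(Bt^2)$ time, and lists $g^{-1}(b)$ in $\Ot(Bt^2+|g^{-1}(b)|)$ time. It can be built deterministically in $\Ot(Nt/B)$ time and $\Ot(N/B+d)$ space.
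\end{theorem}

\noindent Throughout, let $M=N/B$ and $m=N/(8t)$. Note that $1\le m\le M/8$.

\subsection{Overview}

Like earlier solutions, we cover the domain by chains that alternate between hashing and evaluating $g$, and we store only the ends of each chain. Consider the case $B=t$. The rainbow tables of~\cite{NS} then have about $t^2$ columns in total, each with its own hash function. A column holds only about $N/t^2$ points, but they may lie anywhere in $[N]$. It is therefore unclear how to find a good hash function for a column in time close to the size of the column.

We instead partition $[N]$ into $t$ slices of size $M$, on which $g$ has $\Oh(N)$ collisions in total. We use $\Ot(t)$ layers, and each layer sends all $m=M/8$ chains into one slice. We can then spend $\Ot(M)$ time on a layer, which is enough to examine its entire slice. The price is that a constant fraction of the chains may collide in every layer. To keep them apart, each chain also carries a tag from $[B]$, which is a hash of its previous state. On average only $\Oh(m/t)$ chains per layer agree with another chain in both value and tag, and we can afford to cut these. A query tries all layers and all tags.

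\subsection{The Data Structure}

A \emph{slice} is a set $Q\subseteq[N]$ of size $M$ together with a bijection $e\colon[M]\to Q$ that can be stored in $\Ot(1)$ space and evaluated in $\Ot(1)$ time. A \emph{state} is a pair $(b,r)$ of a value $b$ and a \emph{tag} $r\in[B]$. We regard states as keys.

There are $L=\Oh(t\log N)$ \emph{layers}. Layer $j\in[L]$ consists of the bijection $e_j$ of a slice, a hash function $h_j$ with range $[M]$, and a hash function $\pi_j$ with range $[B]$. For a state $v$ we define
\[
\pt_j(v)=e_j(h_j(v)) \qquad\text{and}\qquad \nx_j(v)=\bigl(g(\pt_j(v)),\,\pi_j(v)\bigr).
\]
A \emph{chain} is a sequence of states $v_i,\ldots,v_k$, where $0\le i\le k\le L$ and $v_{j+1}=\nx_j(v_j)$ for $i\le j<k$. It \emph{occupies} the positions $(j,v_j)$ for $i\le j\le k$, and it \emph{covers} the points $\pt_j(v_j)$ for $i\le j<k$.

The preprocessing produces a collection of chains and a set $R\subseteq[N]$ with the following properties.
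\begin{enumerate}
\item[(i)] No position is occupied by two chains.
\item[(ii)] Every point of $[N]\setminus R$ is covered by some chain.
\item[(iii)] The number of chains and the size of $R$ are $\Oh(m\log N)$.
\end{enumerate}
We store the layers, the set $R$ sorted by $g$-value, and a dictionary that maps the last position of each chain to its first position. This takes $\Ot(t+m)=\Ot(N/t)$ space.

\subsection{Answering a Query}

Given $b$, we first report the points of $R$ with value $b$. Then, for every $j\in\{1,\ldots,L\}$ and $r\in[B]$, we start a walk at position $(j,(b,r))$. The walk applies $\nx_j,\nx_{j+1},\ldots$ and looks up each position it visits, including the initial one, in the dictionary. If it reaches index $L$ without a match, it is abandoned. Otherwise it stops at the first match. We then regenerate the matching chain from its first position and report the covered points that have value $b$. Duplicates are discarded.

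\subsubsection{Correctness}
Only points with value $b$ are reported. Suppose that $g(x)=b$ and $x\notin R$. By (ii), some chain $v_i,\ldots,v_k$ has $x=\pt_{j-1}(v_{j-1})$ for an index $j$ with $i<j\le k$. Then $v_j=(b,r)$ for some tag $r$, so one of the walks starts at $(j,v_j)$ and follows this chain. By (i), the positions it visits before $(k,v_k)$ belong to no other chain, and hence are not in the dictionary. The walk therefore stops at $(k,v_k)$, and $x$ is reported.

There are $LB$ walks, and each takes $\Ot(L)$ time including the regeneration. This gives $\Ot(Bt^2)$ time, plus the time for reporting points of $R$. If one preimage is enough, we report at most one point of $R$.

\subsection{Preprocessing}

The construction rests on three lemmas, which are proved in Section~\ref{sec:hash}. The algorithms in all three are deterministic. The first lemma provides the slices.

\begin{lemma}\label{lem:slices}
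Let $g$ be a partial function on $[N]$ that can be evaluated in $\Ot(1)$ time, is defined on $n$ points, and takes $d$ distinct values. In $\Ot(N)$ time and $\Ot(B+d)$ space we can partition $[N]$ into $B$ slices such that
\[
\sum_{Q} C_g(Q)\le n+\frac{2\,C_g([N])}{B},
\]
where the sum ranges over the slices.
\end{lemma}

\noindent The second lemma provides $h_j$. It says that a layer reaches its share of the remaining points, and that it creates many collisions only if it reaches correspondingly more.

\begin{lemma}\label{lem:layer}
Let $\gamma$ be a function on $[M]$, given as a table, and let $C$ be the number of pairs $(u,u')\in[M]^2$ with $\gamma(u)=\gamma(u')$. Let $U\subseteq[M]$ be nonempty, and let $V$ be a set of $m$ keys, where $1\le m\le M/8$. In $\Ot(M)$ time and space we can find a hash function $h$ with range $[M]$ such that
\begin{equation}\label{eq:layer}
\frac{|h(V)\cap U|}{|U|}\;\ge\;\frac{m}{2M}+\frac{M}{8mC}\,E,
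\end{equation}
where $E$ is the number of ordered pairs of distinct $v,v'\in V$ with $\gamma(h(v))=\gamma(h(v'))$.
\end{lemma}

\noindent The third lemma provides $\pi_j$.

\begin{lemma}\label{lem:tags}
Let $V$ be a set of $m$ keys, each labeled with a value, and let $E$ be the number of ordered pairs of distinct keys with the same label. In $\Ot(m)$ time and space we can find a hash function $\pi$ with range $[B]$ such that at most $2E/B$ of these pairs $(v,v')$ satisfy $\pi(v)=\pi(v')$.
\end{lemma}

\subsubsection{Building the structure}
We compute slices for $g$ by Lemma~\ref{lem:slices} and then create the layers one at a time. When layer $j$ is created there are exactly $m$ open chains. Their last states are distinct and form a set $V_j$. Initially $R$ is empty, and we open one chain at each state of $V_0=\{(0,0),(1,0),\ldots,(m-1,0)\}$.

We treat the slices in turn. For a slice $Q$ with bijection $e$ we tabulate $\gamma=g\circ e$ and set $U=[M]$. As long as $U$ is nonempty, we create the next layer $j$ as follows.
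\begin{enumerate}
\item Set $e_j=e$, and obtain $h_j$ from Lemma~\ref{lem:layer} applied to $\gamma$, $U$ and $V_j$.
\item Label each $v\in V_j$ with $\gamma(h_j(v))$, and obtain $\pi_j$ from Lemma~\ref{lem:tags}.
\item For each state in $\nx_j(V_j)$, pick one $v\in V_j$ that is mapped to it, and extend the chain of $v$ by that state.
\item For each $v\in V_j$ that was not picked, \emph{cut} its chain: close it at position $(j,v)$ and add $\pt_j(v)$ to $R$.
\item Form $V_{j+1}$ by adding states of $V_0\setminus\nx_j(V_j)$ to $\nx_j(V_j)$ until there are $m$ states. Open a new chain at index $j+1$ for each added state.
\item Remove $h_j(V_j)$ from $U$.
\end{enumerate}
After the last slice we close all open chains.

\subsection{Analysis}

The chains that occupy a position with index $j$ correspond one-to-one to the states of $V_j$, so (i) holds. When an element $u$ is removed from $U$, the point $e(u)$ has been covered in step~3 or added to $R$ in step~4, so (ii) holds.

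By~\eqref{eq:layer}, each layer removes at least a fraction $m/(2M)$ of $U$. A slice thus receives at most $(2M/m)\ln M+1$ layers. Since $BM/m=8t$, we get $L\le16t\ln M+B=\Oh(t\log N)$.

To prove (iii) we count the cuts. Fix a slice $Q$. For a layer $j$ of this slice, let $n_j$ be the size of $U$ before the layer, let $G_j$ be the number of elements it removes, and let $E_j$ be the number $E$ in~\eqref{eq:layer}. We have
\[
\frac{G_j}{n_j}\le\frac1{n_j}+\frac1{n_j-1}+\cdots+\frac1{n_j-G_j+1},
\]
and over the layers of $Q$ each of the terms $1,\frac12,\ldots,\frac1M$ appears once on the right. Hence $\sum_j G_j/n_j\le1+\ln M$, and~\eqref{eq:layer} gives
\[
\sum_j E_j\le\frac{8m\,C_g(Q)}{M}\,(1+\ln M).
\]
A chain is cut in layer $j$ only if its state agrees with another state of $V_j$ in both its label and its value under $\pi_j$. By Lemma~\ref{lem:tags} this happens to at most $2E_j/B$ chains. Lemma~\ref{lem:slices} gives $\sum_Q C_g(Q)=\Oh(N)$, so the total number of cuts is at most
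\[
\frac{16m}{BM}\,(1+\ln M)\sum_Q C_g(Q)=\Oh(m\log N).
\]
We start with $m$ chains, and each cut adds one chain and at most one point of $R$. This proves (iii).

Finding and tabulating the slices takes $\Ot(N)$ time, and each layer takes $\Ot(M)$ time. The total is $\Ot(N+LM)=\Ot(Nt/B)$. We keep $\gamma$ and $U$ for one slice at a time, and $B\le t\le N/t\le M$, so the working space is $\Ot(M+d)$. This completes the proof of Theorem~\ref{thm:listing}.

\section{Trade-Offs for Arbitrary Functions}\label{sec:tradeoffs}

An arbitrary function may have too many collisions for Theorem~\ref{thm:listing}. We avoid this by working with the sorted order of its values.

Let $\prec$ be a total order on $[N]$, given by a comparison oracle. The \emph{rank} of a point is the number of points that precede it. A \emph{rank query} asks for the rank of a given point, and a \emph{selection query} asks for the point of a given rank. A \emph{search query} supplies a predicate, evaluated in unit time, that is false on an initial segment of the order and true on the rest. It asks for the first point on which the predicate is true, if there is one.

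To invert $f$, we order the points lexicographically by $(f(x),x)$. Given $y$, we search with the predicate $f(x)\ge y$ and test whether the answer has value $y$.

\subsection{Buckets}

We first divide the order into intervals of nearly equal size. To do this in small space we use the sampling method of Munro and Paterson~\cite{MP}, and we include the short proof.

\begin{lemma}\label{lem:buckets}
Let $B\le\sqrt N$ be a power of two. In $\Ot(N)$ time and $\Ot(N/B)$ space we can deterministically partition the order into intervals, called \emph{buckets}, of at least $B$ and fewer than $3B$ points, and find the size and the last point of each bucket.
\end{lemma}

\begin{proof}
Let $K$ be the smallest power of two with $K\ge(N/B)\log N$. If $K\ge N$ we can afford to sort all points, so assume that $K<N$. We read $[N]$ in blocks of $K$ points and sort each block into a list of level $0$. Whenever two lists have the same level $i$, we merge them and keep the entries in positions $2,4,\ldots,2K$ as a list of level $i+1$. We hold $\Oh(\log N)$ lists at any time and end with a single list $W$ of level $\log(N/K)$. This list contains the last point of the order.

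Give the entries of a list of level $i$ weight $2^i$, and give unread points weight $1$. Let $I$ be an initial segment of the order. A merge of two lists of level $i$ lowers the total weight in $I$ by $0$ or $2^i$, and there are $N/(2^{i+1}K)$ such merges. Therefore
\[
|I|-\frac{N}{2K}\log N\;\le\;\frac NK\,|I\cap W|\;\le\;|I| .
\]
It follows that cutting the order after each point of $W$ gives intervals of size at most $\frac NK+\frac N{2K}\log N\le B$. A second pass over $[N]$, with a binary search in $W$ for each point, yields their exact sizes.

We now join consecutive intervals from left to right, closing a bucket as soon as it has at least $B$ points. Such a bucket has fewer than $2B$ points. Fewer than $B$ points are left at the end, and we add them to the last bucket.
\qed
\end{proof}

\subsection{The Fiat--Naor Trade-Off}

\begin{theorem}\label{thm:main}
For every total order on $[N]$ and every $1\le t\le\sqrt N$, there is a data structure of size $\Ot(N/t)$ that answers search, rank and selection queries in $\Ot(t^3)$ time, and lists the points of any $k$ consecutive ranks in $\Ot(t^3+kt^2)$ time. A search evaluates its predicate $\Oh(\log N)$ times. The data structure can be built deterministically in $\Ot(N)$ time and $\Ot(N/t)$ space. In particular, these bounds hold for inverting any function on $[N]$.
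\end{theorem}

\subsubsection{The Data Structure}
We apply Lemma~\ref{lem:buckets} with $B=t$ and store the last point of each bucket along with its rank. Let $g(x)$ be the index of the bucket that contains $x$, which we can compute by binary search among the stored points. We also store the data structure of Theorem~\ref{thm:listing} for $g$.

\subsubsection{Answering a Query}
A binary search among the stored points identifies the relevant bucket. For a rank query this is the bucket of the given point, and for a selection query it is the bucket that contains the given rank. For a search query it is the first bucket whose last point satisfies the predicate; if there is no such bucket, then no point satisfies it. We list the bucket, sort it, and read off the answer, using a second binary search for a search query. To list $k$ consecutive ranks we do the same for every bucket that contains one of them.

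\subsubsection{Analysis}
The function $g$ takes at most $N/t$ values and satisfies $C_g([N])\le3tN$. Theorem~\ref{thm:listing} thus applies with $B=t$. It gives $\Ot(N)$ preprocessing time, $\Ot(N/t)$ working space, and $\Ot(t^3)$ time per listed bucket. Since $k$ consecutive ranks meet at most $2+k/t$ buckets, Theorem~\ref{thm:main} follows.

\subsubsection{Applications}
The first application derandomizes the 3SUM-indexing trade-off of~\cite{KP,GGHPV}.

\begin{corollary}\label{cor:sum}
Let $A$ and $A'$ be arrays of $n$ numbers that can be added and compared in constant time, and let $1\le t\le n$. In $\Ot(n^2)$ time and $\Ot(n^2/t)$ space we can deterministically build a data structure that does each of the following in $\Ot(t^3)$ time: find a pair $(i,j)$ for which $A[i]+A'[j]$ equals a given number, count the pairs whose sum lies in a given interval, and find the sum of a given rank.
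\end{corollary}

\begin{proof}
Order the $N=n^2$ pairs by $(A[i]+A'[j],i,j)$ and apply Theorem~\ref{thm:main}. Counting takes two searches and two rank queries.
\qed
\end{proof}

\begin{corollary}\label{cor:text}
For a read-only string of length $n$ over an alphabet $[n^{\Oh(1)}]$ and any $1\le t\le n^{1/4}$, we can deterministically build an index in $\Ot(nt)$ time and $\Ot(n/t)$ space with the following properties. It returns any entry of the suffix array or its inverse in $\Ot(t^4)$ time. It counts the occurrences of a pattern $P$ in $\Ot(|P|+t^4)$ time, and lists them in $\Ot(t^3)$ additional time per occurrence.
\end{corollary}

\begin{proof}
The longest common prefix of two suffixes can be found in $\Oh(t)$ time with a data structure of size $\Oh(n/t)$~\cite{BGKLV}. When $n/t\ge n^{\Omega(1)}$, such a data structure can be built deterministically in $\Oh(n)$ time and $\Oh(n/t)$ space~\cite{KS}. We can therefore compare two suffixes in $\Oh(t)$ time. Apply Theorem~\ref{thm:main} to the lexicographic order of the suffixes, paying this cost for each comparison. The suffixes that start with $P$ form an interval of the order. Its ends are found by two searches whose predicates take $\Oh(|P|)$ time.
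\qed
\end{proof}

\subsection{Faster Queries in Small Space}

For $t>N^{1/4}$ the query time of Theorem~\ref{thm:main} exceeds the space. Smaller buckets would make listing faster, but we have no room for their boundaries. Following Golovnev et al.~\cite{GGPS}, we let the query algorithm regenerate a sample of the domain instead of storing it. Their sample comes from shared randomness. Ours is a union of a few slices.

\begin{theorem}\label{thm:small}
For every total order on $[N]$ and every $N^{1/4}\le t\le\sqrt N$, there is a data structure of size $\Ot(N/t)$ that answers search queries, and hence inversion queries, in $\Ot(t\sqrt N)$ time. It can be built deterministically in $\Ot(t^2\sqrt N)$ time and $\Ot(t\sqrt N)$ space.
\end{theorem}

\noindent Let $B=\sqrt N/t$, so that $1\le B\le t$ and $M=N/B=t\sqrt N$. During preprocessing we compute the buckets of Lemma~\ref{lem:buckets} for this $B$.

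\begin{lemma}\label{lem:sample}
In $\Ot(N)$ time and $\Ot(M)$ space we can deterministically find $\Oh(\log N)$ slices whose union $Y$ meets every bucket.
\end{lemma}

\begin{proof}
Suppose that the slices chosen so far miss $k>0$ buckets, which contain $n\ge kB$ points in total. Let $g'$ map each of these points to the index of its bucket, and leave $g'$ undefined elsewhere. Then $C_{g'}([N])\le3Bn$, so Lemma~\ref{lem:slices} gives $B$ slices with $\sum_Q C_{g'}(Q)\le7n$.

Consider the intersections of these slices with the missed buckets. Their sizes sum to $n$, and the squares of their sizes sum to at most $7n$. By the Cauchy--Schwarz inequality, at least $n/7\ge kB/7$ of the intersections are nonempty. Hence some slice meets at least $k/7$ of the missed buckets. We find it by enumerating the slices and add it to our collection. After $\Oh(\log N)$ rounds no bucket is missed.
\qed
\end{proof}

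\subsubsection{The Data Structure}
Let $g(x)$ be the number of points of $Y$ that precede $x$. Given $Y$ in sorted order, we can evaluate $g$ by binary search. We store the descriptions of the slices that form $Y$ and the data structure of Theorem~\ref{thm:listing} for $g$. The buckets and the sorted copy of $Y$ are discarded.

\subsubsection{Answering a Query}
We enumerate and sort $Y$, which lets us evaluate $g$ for the rest of the query. Let $b$ be the number of points of $Y$ on which the predicate is false. If the answer $x$ exists, these are exactly the points of $Y$ that precede $x$, so $g(x)=b$. We list $g^{-1}(b)$ and return its first point that satisfies the predicate, if there is one.

\subsubsection{Analysis}
Each set $g^{-1}(b)$ is an interval of the order in which only the last point can belong to $Y$. Without its last point the interval contains no whole bucket, and so meets at most two buckets. Hence $|g^{-1}(b)|\le6B$ and $C_g([N])\le6BN$. Moreover, $g$ takes at most $|Y|+1=\Ot(M)$ values.

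By Theorem~\ref{thm:listing}, a query takes $\Ot(M+Bt^2)=\Ot(t\sqrt N)$ time. As in~\cite{GGPS}, it also uses this much temporary space. The preprocessing takes $\Ot(Nt/B)=\Ot(t^2\sqrt N)$ time and $\Ot(M)$ space. This proves Theorem~\ref{thm:small}.

\subsection{Functions with Few Collisions}

When $f$ has few collisions we do not need buckets at all.

\begin{theorem}\label{thm:collision}
Let $f$ be a function on $[N]$ with collision probability $q$, and let $1\le t\le\sqrt N$. There is a data structure of size $\Ot(N/t)$ that inverts $f$ in $\Ot(t^2Nq)$ time. It can be built deterministically in $\Ot(N+t/q)$ time and $\Ot(N)$ space.
\end{theorem}

\begin{proof}
Compute $q$ by sorting the values of $f$. If $Nq>t$, use Theorem~\ref{thm:main}. Otherwise let $B$ be the smallest power of two with $B\ge Nq$. Since $Nq\ge1$, we have $B\le2Nq$. Also $B\le t$ and $C_f([N])\le BN$, so Theorem~\ref{thm:listing} applies with $g=f$ and gives the stated bounds.
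\qed
\end{proof}

\section{Selecting the Hash Functions}\label{sec:hash}

It remains to prove Lemmas~\ref{lem:slices}--\ref{lem:tags}. In each proof we choose one hash bit at a time from a family of polylogarithmic size. We try every member of the family and keep the one that is best for a quantity that we can compute exactly.

\subsection{Hash Bits}

We use the powering construction of Alon et al.~\cite{AGHP}. Let $2^\ell$ be the smallest power of two that is at least $2w\log N$, and identify the field $\mathbb F$ of order $2^\ell$ with the vector space $\{0,1\}^\ell$. This field can be constructed by exhaustive search in $\Ot(1)$ time. For a key $v=v_0\cdots v_{w-1}$ and $\zeta\in\mathbb F$, let $\phi_\zeta(v)=\sum_i v_i\zeta^i$. The family $\Fam$ contains the function
\[
\chi(v)=\langle\phi_\zeta(v),\omega\rangle\oplus\xi
\]
for each $\zeta\in\mathbb F$, $\omega\in\{0,1\}^\ell$ and $\xi\in\{0,1\}$, where the inner product is taken modulo $2$. Thus $|\Fam|=\Oh(\log^4N)$, and a sequence of at most $\log N$ members of $\Fam$ is a hash function. Put $\theta=1+1/(2\log N)$, and note that $\theta^{\log N}<2$.

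\begin{lemma}\label{lem:bits}
Choose $\chi\in\Fam$ by drawing $\zeta$, $\omega$ and $\xi$ uniformly and independently. Then $\chi(v)$ is uniform for every key $v$. For distinct keys $v$ and $v'$, the pair $(\chi(v),\chi(v'))$ takes each of its four values with probability at most $\theta/4$.
\end{lemma}

\begin{proof}
For fixed $\zeta$ and $\omega$, the bit $\xi$ makes $\chi(v)$ uniform and does not affect $\chi(v)\oplus\chi(v')$. The difference $\phi_\zeta(v)-\phi_\zeta(v')$ is a nonzero polynomial in $\zeta$ of degree less than $w$, so it vanishes with some probability $p\le1/(2\log N)$. If it does not vanish, then $\omega$ makes $\chi(v)\oplus\chi(v')$ uniform, and each value of the pair has probability $1/4$. If it vanishes, each value has probability at most $1/2$. The total is at most $(1+p)/4\le\theta/4$.
\qed
\end{proof}

\subsection{Choosing the Tags}

\begin{proof}[of Lemma~\ref{lem:tags}]
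We choose the $\log B$ bits of $\pi$ in order. Call an ordered pair of distinct keys \emph{unresolved} if the keys have the same label and agree on the bits chosen so far. By Lemma~\ref{lem:bits}, a random next bit leaves such a pair unresolved with probability at most $\theta/2$. For each $\chi\in\Fam$ we count, by sorting, the pairs that would stay unresolved, and we keep a $\chi$ with the smallest count. In the end at most $(\theta/2)^{\log B}E\le2E/B$ pairs are unresolved. We perform $\Ot(1)$ sorts of $m$ items.
\qed
\end{proof}

\subsection{Choosing the Slices}

\begin{proof}[of Lemma~\ref{lem:slices}]
Let $\beta=\log B$, and write a point of $[N]$ as $(\sigma,u)$ with $\sigma=\sigma_1\cdots\sigma_\beta\in\{0,1\}^\beta$ and $u\in[M]$. We define a set $Q_s$ for every bit string $s$ of length at most $\beta$. For the empty string it is $[N]$. For $|s|<\beta$ we choose a function $\chi_s\in\Fam$ and set
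\[
Q_{s0}=\{(\sigma,u)\in Q_s : \sigma_{|s|+1}=\chi_s(u)\},\qquad Q_{s1}=Q_s\setminus Q_{s0}.
\]
Membership in $Q_s$ determines the first $|s|$ bits of $\sigma$ from $u$ and imposes no other condition. We can therefore enumerate $Q_s$ in $\Ot(1)$ time per point, using the functions chosen for the proper prefixes of $s$. For $|s|=\beta$ the set $Q_s$ contains exactly one point for each $u$, so it is a slice.

We choose $\chi_s$ to minimize $C_g(Q_{s0})+C_g(Q_{s1})$. For a given candidate, this sum is found in one pass over $Q_s$ with a dictionary of at most $2d$ counters. The sets $Q_s$ with a fixed $|s|$ partition $[N]$, so the total time is $\Ot(N)$. The counters and the chosen functions take $\Ot(d+B)$ space.

Let $C'(Q)$ be the number of pairs $((\sigma,u),(\sigma',u'))$ counted by $C_g(Q)$ that have $u\ne u'$. Whether a pair with $u=u'$ is split does not depend on $\chi_s$. Our choice therefore also minimizes $C'(Q_{s0})+C'(Q_{s1})$. By Lemma~\ref{lem:bits}, a random $\chi_s$ keeps a pair with $u\ne u'$ together with probability at most $\theta/2$. Hence
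\[
C'(Q_{s0})+C'(Q_{s1})\le\frac\theta2\,C'(Q_s).
\]
In a slice, two points with the same $u$ are equal. It follows that
\[
\sum_{|s|=\beta}C_g(Q_s)=n+\sum_{|s|=\beta}C'(Q_s)\le n+\Bigl(\frac\theta2\Bigr)^{\beta}C'([N])\le n+\frac{2\,C_g([N])}{B},
\]
as claimed.
\qed
\end{proof}

\subsection{Choosing the Points of a Layer}

\begin{proof}[of Lemma~\ref{lem:layer}]
Let $\alpha=m|U|/M$ and $\rho=8m^2C/M^2$. For $u,u'\in[M]$ we define a reward and a nonnegative cost by
\[
a(u)=\frac{\mathbf 1[u\in U]}{\alpha},\qquad
c(u,u')=\frac{\mathbf 1[u=u'\in U]}{\alpha}+\frac{\mathbf 1[\gamma(u)=\gamma(u')]}{\rho}.
\]
We write $\bar a(Z)$ and $\bar c(Z\times Z')$ for their averages over the given sets.

We choose the $\kappa=\log M$ bits of $h$ in order. After $i$ bits have been chosen, let $Z_v\subseteq[M]$ consist of the $2^{\kappa-i}$ numbers whose first $i$ bits are the bits assigned to $v$. Define
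\[
\Psi_i=\sum_{v\in V}\bar a(Z_v)\;-\;\theta^{\kappa-i}\sum_{v\ne v'}\bar c(Z_v\times Z_{v'}),
\]
where the second sum ranges over the ordered pairs of distinct keys of $V$. As the next bit we take a $\chi\in\Fam$ that maximizes $\Psi_{i+1}$.

For $i=0$ every $Z_v$ is $[M]$. The first sum is then $1$, and the second is at most
\[
m^2\Bigl(\frac{|U|}{M^2\alpha}+\frac{C}{M^2\rho}\Bigr)=\frac mM+\frac18\le\frac14 .
\]
Since $\theta^\kappa<2$, we get $\Psi_0\ge1/2$.

Now consider a random next bit. By Lemma~\ref{lem:bits} it selects each half of $Z_v$ with probability $1/2$, so the first sum is unchanged in expectation. For $v\ne v'$ it selects each of the four quarters of $Z_v\times Z_{v'}$ with probability at most $\theta/4$. As $c$ is nonnegative, the second sum grows by a factor of at most $\theta$ in expectation. The expectation of $\Psi_{i+1}$ is thus at least $\Psi_i$, and our choice satisfies $\Psi_{i+1}\ge\Psi_i$. We conclude that $\Psi_\kappa\ge1/2$.

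For $i=\kappa$ we have $Z_v=\{h(v)\}$. Let $k_u$ be the number of keys $v\in V$ with $h(v)=u$. The expression $k_u-k_u(k_u-1)$ is zero for $k_u=0$ and never exceeds one. Therefore
\[
\frac12\le\Psi_\kappa=\frac1\alpha\sum_{u\in U}\bigl(k_u-k_u(k_u-1)\bigr)-\frac E\rho\le\frac{|h(V)\cap U|}{\alpha}-\frac E\rho .
\]
Multiplying by $\alpha/|U|=m/M$ and rearranging gives~\eqref{eq:layer}.

Finally, we show how to evaluate $\Psi_i$ in $\Ot(M)$ time and space. For each prefix $p\in\{0,1\}^i$, let $n_p$ be the number of keys whose chosen bits spell $p$. The first sum is determined by the numbers $n_p$ and by the number of elements of $U$ with each prefix. For the second sum, let $\eta$ be a partial function on $[M]$, and let $\mu_{p,b}$ be the number of $u\in[M]$ with prefix $p$ and $\eta(u)=b$. The number of tuples $(v,v',u,u')$ with $v\ne v'$, $u\in Z_v$, $u'\in Z_{v'}$ and $\eta(u)=\eta(u')$ is
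\[
\sum_b\Bigl(\sum_p n_p\,\mu_{p,b}\Bigr)^2-\sum_{p,b}n_p\,\mu_{p,b}^2 .
\]
At most $M$ of the numbers $\mu_{p,b}$ are nonzero, so sorting lets us compute this expression in $\Ot(M)$ time. We do so once with $\eta$ the identity on $U$ and once with $\eta=\gamma$. Dividing the results by $4^{\kappa-i}\alpha$ and $4^{\kappa-i}\rho$, respectively, and adding them gives the second sum. All numbers involved are rationals of $\Ot(1)$ bits, so the arithmetic can be done exactly. We evaluate the potential $\kappa|\Fam|=\Ot(1)$ times, which gives the claimed time and space.
\qed
\end{proof}

\end{document}
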